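\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exem}[prop]{Example}

\def\A{\mathbf A}
\def\PP{\mathbf P}
\def\ZZ{\mathbf Z}
\def\QQ{\mathbf Q}
\def\FF{\mathbf F}
\def\OO{\mathscr O}
\def\II{\mathscr I}
\def\KK{\mathscr K}
\def\RR{\mathscr R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}

\begin{document}
\title{On the affine varieties sharing an \'etale cover with affine space in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. This paper determines, in every dimension, the smooth affine varieties over $k$ which have the same universal cover as affine space. The answer, given in Theorem~\ref{main}, is that \emph{a smooth affine variety of dimension $n$ has a finite \'etale cover in common with $\A^n_k$ if and only if its Chern classes are torsion in the Chow ring}. For instance, in a given dimension, all smooth affine hypersurfaces, all connected linear algebraic groups and all complements of hypersurfaces in projective space have isomorphic universal covers and commensurable fundamental groups.

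Our starting point is the work of Zapponi~\cite{Zapponi}, who showed that a smooth affine curve is itself an \'etale cover of the line exactly when it carries a nowhere vanishing exact differential form. Tamagawa studied \'etale multisections over affine curves and proved that any two smooth affine curves over $\overline\FF_p$ have a common \'etale cover (cf.~\cite{Tamagawa_1}, \cite{Tamagawa_2}). We claim no novelty for the one-dimensional case of our criterion. In higher dimension, Kedlaya~\cite{Kedlaya} proved that every smooth variety is a union of open subsets which are \'etale covers of $\A^n_k$, and Achinger~\cite{Achinger} proved that an affine variety with an \'etale map to $\A^n_k$ also has a finite one. These two results require either shrinking the variety or having \'etale coordinates from the start.

When the variety is given, there are two obstructions: the cotangent bundle may be non-trivial, and a trivial cotangent bundle may have no basis of exact forms. An explicit cover, of degree bounded in terms of $n$ and $p$, removes the second one. For the first we prove that \emph{a vector bundle on an affine $\FF_p$-scheme is trivialized by a finite \'etale cover if and only if its reduced class in $K_0$ is torsion} (Theorem~\ref{bundles}). The method gives two further results. A smooth quasi-projective scheme over an affine base of characteristic $p$ has a section over a finite \'etale cover as soon as it has one over a finite flat cover with complete intersection fibres (Theorem~\ref{skolem}). Moreover, \emph{every open differential relation on a smooth affine variety which has a formal solution has a true solution on a finite \'etale cover} (Theorem~\ref{hprinciple}). We do not decide, for $n\geq2$, which varieties are themselves \'etale covers of $\A^n_k$.

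Section~1 collects conventions and standard facts. Section~2 treats varieties with trivial cotangent bundle by a direct computation. Section~3 constructs \'etale quasi-sections, and Section~4 combines this construction with algebraic $K$-theory to prove the main theorem. Section~5 deals with differential relations, and Section~6 contains examples.

\section{Conventions and standard facts}

All rings are commutative $\FF_p$-algebras, and $F$ denotes the absolute Frobenius. Varieties are integral. An \emph{\'etale cover} is a finite, \'etale and surjective morphism. Two smooth varieties over $k$ are \emph{commensurable} if some variety is an \'etale cover of both. Taking connected components of fibre products shows that this is an equivalence relation. A \emph{quasi-section} of a morphism $X\to S$ is a finite surjective $S$-scheme $Z$ together with an $S$-morphism $Z\to X$. We call it \'etale, syntomic, etc.\ if $Z\to S$ is so. We write $\widetilde K_0(A)\subset K_0(A)$ for the subgroup of elements whose rank is everywhere zero.

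Let $B$ be a finite $A$-algebra which is \emph{syntomic}, i.e.\ flat and finitely presented, with local complete intersection fibres. If $B=C/I$ with $C$ smooth over $A$, then $I/I^2$ is a projective $B$-module, and we set
$$\lambda(B/A)=[\Omega^1_{C/A}\otimes_CB]-[I/I^2]\in\widetilde K_0(B).$$
This is the class of the cotangent complex. It is therefore independent of the presentation, it commutes with base change, and
\begin{equation}\label{additive}
\lambda(B'/A)=\lambda(B'/B)+\lambda(B/A)\otimes_BB'
\end{equation}
for $B'$ finite and syntomic over $B$. Borrowing a word from the theory of framed correspondences (cf.~\cite{EHKSY}), we say that $B$ is \emph{framed} if it is finite, syntomic and faithfully flat over $A$ and $\lambda(B/A)=0$. \'Etale covers are framed, and so is $A[x]/(f)$ for $f$ monic of positive degree. Framed algebras are stable under base change and composition, hence under tensor product.

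An \emph{\'etale neighbourhood} of a closed subscheme $Z$ of an affine scheme $Y$ is an affine \'etale $Y$-scheme $N$ such that $N\times_YZ\to Z$ is an isomorphism. Any open subset of $N$ containing $Z$ contains a principal open subset containing $Z$, so $N$ can be shrunk around $Z$ while remaining affine. We use the following facts, where $S$ is affine and noetherian and $Y$ is an affine $S$-scheme.
\begin{itemize}
\item[(a)] If $X$ is smooth and affine over $S$, any $S$-morphism $Z\to X$ extends to an \'etale neighbourhood of $Z$ in $Y$ (cf.~\cite{Elkik}).
\item[(b)] If $Y_1\to Y$ is finite, any open and closed subscheme of $Y_1\times_YZ$ extends to an open and closed subscheme of $Y_1\times_YN$ for some \'etale neighbourhood $N$ of $Z$. This is the lifting of idempotents over henselian pairs (cf.~\cite[Ch.~XI]{Raynaud}).
\item[(c)] If $X$ is quasi-projective over $S$, there is a torsor $X'\to X$ under a vector bundle with $X'$ affine (cf.~\cite{Jouanolou}). Every morphism from an affine scheme to $X$ lifts to $X'$.
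\end{itemize}

\section{\'Etale covers of affine space. Trivial cotangent bundle}

Adding $p$-th powers can make an \'etale map finite. This device is used in~\cite{Zapponi}, \cite{Kedlaya} and~\cite{Achinger}, and we need it over an arbitrary affine base.

\begin{lemm}\label{finite}
Let $S=\Spec A$ and let $M=\Spec B$ be an $S$-scheme with two $S$-morphisms $t,g:M\to\A^m_S$, where $t$ is finite and $g$ is \'etale. If $q$ is a large enough power of $p$, the functions $f_i=t_i^q+g_i$ define a finite \'etale morphism $f:M\to\A^m_S$.
\end{lemm}

\begin{proof}
The scheme $M$ is smooth over $S$ and $df_i=dg_i$, so $f$ is \'etale. Each $g_i$ satisfies a monic equation with coefficients in $A[t_1,\dots,t_m]$. Let $e$ bound the degrees of these coefficients and take $q>e$. We check the valuative criterion of properness. Consider a homomorphism from $B$ to a valued field which sends $A$ and the $f_i$ into the valuation ring, and put $\mu=\max_i|t_i|$. If $\mu>1$, the monic equations give $|g_i|\leq\mu^e<\mu^q$. Then $\max_i|f_i|=\mu^q>1$, a contradiction. So the $t_i$ lie in the valuation ring, and by integrality so does the image of $B$. Hence $f$ is proper and affine, that is, finite.
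\end{proof}

The next lemma replaces given functions by new ones which have the same differentials and avoid a prescribed hypersurface.

\begin{lemm}\label{key}
Let $A$ be a $k$-algebra, let $u_1,\dots,u_m\in A$, and let $D\in A[c_1,\dots,c_m]$ be a polynomial of degree at most $n$ with $D(0)=1$. Then
$$B=A[c_1,\dots,c_m]\big/\big(c_i^{p(n+1)}-(c_i-u_i)D^p\big)_{1\leq i\leq m}$$
is finite and \'etale over $A$, of degree $(p(n+1))^m$. The element $D$ is invertible in $B$, and $dc_i=du_i$ in $\Omega^1_{B/k}$.
\end{lemm}

\begin{proof}
The polynomial $(c_i-u_i)D^p$ has degree at most $pn+1<p(n+1)$. The leading forms of the equations are thus the $c_i^{p(n+1)}$, and the monomials with all exponents less than $p(n+1)$ form a basis of $B$ over $A$. If $D$ vanished at a point of $\Spec B$, the equations would force every $c_i$ to vanish there, contradicting $D(0)=1$. So $D$ is invertible. The Jacobian matrix of the equations with respect to the $c_i$ is $-D^p$ times the identity, so $B$ is \'etale over $A$. Differentiating the equations over $k$ gives $D^p\,d(c_i-u_i)=0$.
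\end{proof}

\begin{theo}\label{parallel}
Let $U$ be a smooth affine variety of dimension $n$ whose cotangent bundle is trivial. There is a connected \'etale cover $W\to U$, of degree at most $(p(n+1))^{2n}$, such that $W$ is an \'etale cover of $\A^n_k$.
\end{theo}

\begin{proof}
Write $U=\Spec A$ and let $\theta_1,\dots,\theta_n$ be a basis of $\Omega^1_{A/k}$. Let $u_1,\dots,u_{2n}$ be general $k$-linear combinations of a finite set of generators of $A$. The matrices of rank less than $n$ have codimension $n+1$ among $n\times2n$ matrices, so the $du_i$ generate $\Omega^1_{A/k}$. Choose $b_{ji}\in A$ with $\theta_j=\sum_ib_{ji}\,du_i$, and define $D\in A[c_1,\dots,c_{2n}]$ by
$$\bigwedge_{j=1}^n\Big(\theta_j+\sum_ic_i\,db_{ji}\Big)=D\cdot\theta_1\wedge\dots\wedge\theta_n .$$
Then $\deg D\leq n$ and $D(0)=1$. Let $B$ be the algebra of Lemma~\ref{key} and put $h_j=\sum_ib_{ji}c_i\in B$. Since $dc_i=du_i$, we have $dh_j=\theta_j+\sum_ic_i\,db_{ji}$, and therefore
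$$dh_1\wedge\dots\wedge dh_n=D\cdot\theta_1\wedge\dots\wedge\theta_n .$$
As $D$ is invertible in $B$, the morphism $h:\Spec B\to\A^n_k$ is \'etale. Let $W$ be a connected component of $\Spec B$. Lemma~\ref{finite}, applied to $h$ and to a Noether normalization of $W$, gives a finite \'etale morphism $W\to\A^n_k$.
\end{proof}

\section{A relative interlude. \'Etale quasi-sections}

To trivialize a vector bundle on an \'etale cover is to find an \'etale quasi-section of its scheme of bases. Ramified quasi-sections are easier to produce, and we show here that framed ones can be exchanged for \'etale ones. Since the schemes involved are not proper over the base, the difficulty is to preserve finiteness. We start with a form of Noether normalization. The stabilization of $H^1$ in its proof is a classical argument of Zariski~\cite{Zariski}.

\begin{lemm}\label{noether}
Let $S$ be an affine noetherian scheme, let $m\geq1$, and let $Y$ be an \'etale neighbourhood of the zero section of $\A^m_S$. Some open subscheme $Y'\subset Y$ admits a finite surjective $S$-morphism to $\A^m_S$.
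\end{lemm}

\begin{proof}
Let $T=\A^{m-1}_S$, with coordinates $b_2,\dots,b_m$, and let $C\to\A^1_T$ be the pull-back of $Y$ under
$$\A^1_T\longrightarrow\A^m_S,\qquad(z,b_2,\dots,b_m)\longmapsto(z,zb_2,\dots,zb_m).$$
Then $C$ is a smooth affine curve over $T$. Its closed subscheme $E=\{z=0\}$ maps isomorphically to $T$, and $C\setminus E$ is identified with the open subscheme of $Y$ where the first coordinate is invertible.

Embed $C$ as an open subscheme in a projective $T$-scheme $\overline C$, and let $\II$ be the ideal sheaf of the reduced complement $\partial=\overline C\setminus C$. Being a section, $E$ is closed in $\overline C$. It is an effective Cartier divisor disjoint from $\partial$, and the function $z$ trivializes $\OO_E(E)$. For $j\geq1$ we have an exact sequence
$$0\to\II((j-1)E)\to\II(jE)\to\OO_E(jE)\to0 .$$
Since $E$ is affine, the maps $H^1(\overline C,\II((j-1)E))\to H^1(\overline C,\II(jE))$ are surjective. These are finitely generated modules over a noetherian ring, so the maps are bijective for large $j$. For such a $j$, some global section of $\II(jE)$ restricts to a generator of $\OO_E(jE)$.

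This section has no common zero with the canonical section of $\OO(jE)$. Their ratio is a $T$-morphism
$$\varphi:\overline C\longrightarrow\PP^1_T$$
which sends $\partial$ to $0$ and satisfies $\varphi^{-1}(\infty)=E$ as sets. It is surjective. Indeed, in each geometric fibre over $T$, the closure of the component of $C$ meeting $E$ is a complete curve on which $\varphi$ is non-constant.

The open set $Y'=\varphi^{-1}(\mathbf G_{m,T})$ is contained in $C\setminus E$, hence in $Y$. It is proper and quasi-affine over $\mathbf G_{m,T}$, hence finite. We conclude by composing with the finite surjective morphism $\mathbf G_{m,T}\to\A^1_T=\A^m_S$ given by $w\mapsto w+w^{-1}$.
\end{proof}

\begin{prop}\label{framed}
Let $S$ be an affine noetherian $\FF_p$-scheme and let $X$ be a smooth quasi-projective $S$-scheme. If $X$ has a framed quasi-section, then it has an \'etale quasi-section.
\end{prop}

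\begin{proof}
By (c) we may assume that $X$ is affine. Let $Z\to X$ be a framed quasi-section, and embed $Z$ in some $\A^m_S$ with $m\geq1$, with ideal $I$. The equality $\lambda(Z/S)=0$ says that $I/I^2$ is stably free of rank $m$. After adding coordinates which vanish on $Z$, we may assume that it is free.

By (a), the morphism $Z\to X$ extends to an \'etale neighbourhood $g:N\to\A^m_S$ of $Z$. Choose $t_1,\dots,t_m\in I$ lifting a basis of $I/I^2$. They define a second $S$-morphism
$$t:N\longrightarrow\A^m_S .$$
By Nakayama's lemma we can shrink $N$ so that $Z$ is the inverse image under $t$ of the zero section. The quasi-finite locus of $t$ is open and contains $Z$, so we may also assume that $t$ is quasi-finite.

We next make $t$ finite by an \'etale localization. By Zariski's main theorem, $t$ factors as an open immersion $N\subset\overline N$ followed by a finite morphism $\overline N\to\A^m_S$. In the fibre of $\overline N$ over the zero section, $Z$ is open, and it is closed because it is finite over $S$. By (b) there are an \'etale neighbourhood $Y$ of the zero section and an open and closed subscheme $M\subset\overline N\times_{\A^m_S}Y$ whose fibre over the zero section is $Z$. The points of $M$ which do not lie above $N$ form a closed set. Its image in $Y$ is closed and misses the zero section. After shrinking $Y$ we thus have morphisms
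$$Y\longleftarrow M\longrightarrow N\longrightarrow X$$
with $M\to Y$ finite and $M\to N$ \'etale. Both $M$ and $Y$ are smooth of relative dimension $m$ over $S$, so the finite morphism $M\to Y$ is flat. Its image is therefore open, and it contains the zero section because $Z\to S$ is surjective. Shrinking $Y$ once more, we may assume that $M\to Y$ is surjective.

Let $Y'\subset Y$ be given by Lemma~\ref{noether} and let $M'\subset M$ be its inverse image. Then $M'$ has a finite surjective morphism to $\A^m_S$, through $Y'$, and an \'etale morphism to $\A^m_S$, through $g$. Lemma~\ref{finite} provides a finite \'etale $S$-morphism $f:M'\to\A^m_S$. The image of $f$ is open and closed and meets every fibre of $\A^m_S\to S$, so $f$ is surjective. The inverse image under $f$ of the zero section is an \'etale cover of $S$, and it maps to $X$ through $N$.
\end{proof}

\section{\'Etale covers of affine space. Torsion Chern classes}

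We now study vector bundles in the limit over all framed extensions. The advantage over the universal \'etale cover is that the local rings become strictly henselian, so that rigidity theorems apply. Passing to rings in which all monic polynomials split is a technique familiar from~\cite{Gabber_2}.

\begin{lemm}\label{closure}
Every ring $A$ has an algebra $R$ which is a filtered colimit of framed $A$-algebras, such that every framed $R$-algebra admits an $R$-homomorphism to $R$. For such an $R$, the following properties hold:
\begin{enumerate}
\item The local rings of $R$ are henselian, with algebraically closed residue fields.
\item $H^s_{\rm Zar}(\Spec R,\ZZ/\ell)=0$ for every prime $\ell$ and every $s>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $A_0=A$. Let $A_{j+1}$ be the tensor product over $A_j$ of a set of representatives for the isomorphism classes of framed $A_j$-algebras, and let $R=\varinjlim A_j$. A framed algebra over a filtered colimit of rings comes from a framed algebra over one of its terms. This follows from the usual limit arguments and the fact that $K_0$ commutes with filtered colimits. Hence every framed $R$-algebra comes from some $A_j$ and so maps to $R$. Together with stability under composition, the same remark shows inductively that each $A_j$, and then $R$, is a filtered colimit of framed $A$-algebras.

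Every non-constant monic polynomial over $R$ has a root, so it splits into linear factors. Rescaling the variable shows that the same is true over every localization of $R$. This gives property~1.

By property~1, Zariski and \'etale cohomology of $\ZZ/\ell$ agree on $\Spec R$. Achinger~\cite{Achinger} proved that connected affine $\FF_p$-schemes are $K(\pi,1)$. In particular, an \'etale cohomology class of positive degree with coefficients in $\ZZ/\ell$ on a noetherian affine $\FF_p$-scheme vanishes on some \'etale cover. Any class on $\Spec R$ comes from a finitely generated subring, so it vanishes on an \'etale cover of $\Spec R$. This cover has a section, whence property~2.
\end{proof}

\begin{prop}\label{ktheory}
Let $A\neq0$ be a finitely generated $\FF_p$-algebra and let $R$ be as in Lemma~\ref{closure}. The following properties hold:
\begin{enumerate}
\item Every finitely generated stably free $R$-module is free.
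\item The group $K_0(R)$ is torsion-free.
\item The endomorphism $F^*-1$ of $\widetilde K_0(R)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
For property~1 it suffices, by induction, to show that every unimodular row $(a_0,\dots,a_r)$ over $R$ can be completed to an invertible matrix. Write $a_0=b^{r!}$. The row $(b,a_1,\dots,a_r)$ is unimodular, and a theorem of Suslin~\cite{Suslin_1}, valid over any commutative ring, then says that $(b^{r!},a_1,\dots,a_r)$ can be completed.

Put $d=\dim A$. The ring $R$ is the filtered union of its finite $A$-subalgebras $R_\alpha$, which are noetherian of dimension at most $d$. Let $\ell\neq p$ be a prime. Zariski descent for non-connective $K$-theory~\cite[Theorem~10.3]{TT} gives a spectral sequence with coefficients in $\ZZ/\ell$ for each $R_\alpha$, concentrated in the columns $0\leq s\leq d$. Both $K$-theory and cohomology commute with the passage to the limit, so we obtain a convergent spectral sequence
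\begin{equation}\label{descent}
E_2^{s,t}=H^s_{\rm Zar}(\Spec R,\KK_t)\Longrightarrow K_{t-s}(R;\ZZ/\ell),
\end{equation}
where the stalk of $\KK_t$ at a prime $\mathfrak p$ is $K_t(R_{\mathfrak p};\ZZ/\ell)$.

Since monic polynomials split over $R$, there is a homomorphism $\overline\FF_p\to R$. For $t\geq1$, consider the maps
$$K_t(\overline\FF_p;\ZZ/\ell)\longrightarrow K_t(R_{\mathfrak p};\ZZ/\ell)\longrightarrow K_t(\kappa(\mathfrak p);\ZZ/\ell).$$
The second is bijective by Gabber's rigidity theorem for henselian local rings~\cite{Gabber_1}. The composite is bijective by Suslin's theorem on extensions of algebraically closed fields~\cite{Suslin_2}. Thus $\KK_t$ is the constant sheaf with value $K_t(\overline\FF_p;\ZZ/\ell)$, and by Quillen~\cite{Quillen} this group is $\ZZ/\ell$ for even $t$ and $0$ for odd $t$. By Lemma~\ref{closure}, $E_2^{s,t}=0$ whenever $s,t\geq1$. We also have $E_2^{0,1}=0$. So \eqref{descent} gives
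$$K_1(R;\ZZ/\ell)=0,\qquad K_0(R;\ZZ/\ell)\hookrightarrow H^0(\Spec R,\KK_0).$$
The first group surjects onto the $\ell$-torsion of $K_0(R)$, which therefore vanishes. The second contains $K_0(R)/\ell$. Elements of $\widetilde K_0(R)$ are locally zero, so they vanish in $K_0(R)/\ell$, and $\widetilde K_0(R)$ is $\ell$-divisible.

It remains to treat the prime $p$. On $K_0(R_\alpha)$, the map $F^*$ is the Adams operation $\psi^p$. It acts as $p^i$ on the $i$-th graded piece of the $\gamma$-filtration, and the $(d+1)$-st step of this filtration is zero (cf.~\cite[Ch.~III and~V]{FL}). Passing to the limit, we find
$$\Pi(F^*)=0\ \text{ on }\widetilde K_0(R),\qquad\text{where }\ \Pi(T)=\prod_{i=1}^d(T-p^i).$$
The Frobenius of $R$ is surjective and its kernel consists of nilpotent elements, so $F^*$ is bijective on $K_0(R)$. If $px=0$, then $x\in\widetilde K_0(R)$ and $(F^*)^dx=\Pi(F^*)x=0$, so $x=0$. This proves property~2.

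Finally, $T-1$ divides $\Pi(T)-\Pi(1)$, so the image of $F^*-1$ contains $\Pi(1)\widetilde K_0(R)$. The integer $\Pi(1)$ is prime to $p$, so this subgroup is all of $\widetilde K_0(R)$.
\end{proof}

The following criterion is an affine counterpart of the results of Lange and Stuhler~\cite{LS} on bundles trivialized by \'etale covers of projective curves.

\begin{theo}\label{bundles}
Let $A$ be an $\FF_p$-algebra and let $P$ be a finitely generated projective $A$-module of constant rank $r$. The following conditions are equivalent:
\begin{enumerate}
\item $P$ becomes free on an \'etale cover of $\Spec A$.
\item The element $[P]-r$ of $K_0(A)$ is torsion.
\end{enumerate}
\end{theo}

\begin{proof}
Either condition descends, together with $P$, to a finitely generated subring. We may thus assume that $A$ is finitely generated over $\FF_p$, with connected spectrum.

Suppose that $P\otimes_AB$ is free, where $B$ is finite \'etale of degree $e>0$. Then $[B]\cdot([P]-r)=0$ in $K_0(A)$. The element $[B]-e$ has rank zero and is therefore nilpotent, so a power of $e$ kills $[P]-r$.

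Conversely, assume condition~2. By Proposition~\ref{ktheory}, $P\otimes_AR$ is stably free, and then free. So $P$ becomes free over some framed $A$-algebra. In other words, the scheme of bases of $P$, which is smooth and affine over $A$, has a framed quasi-section. By Proposition~\ref{framed} it has an \'etale one.
\end{proof}

\begin{theo}\label{main}
For a smooth affine variety $U$ of dimension $n$ over $k$, the following conditions are equivalent:
\begin{enumerate}
\item $U$ is commensurable with $\A^n_k$.
\item There is a finite surjective morphism of varieties $f:V\to U$ such that $f^*\Omega^1_U$ is trivial.
\item The Chern classes $c_i(\Omega^1_U)\in\CH^i(U)$ are torsion for $1\leq i\leq n$.
\end{enumerate}
\end{theo}

\begin{proof}
A common \'etale cover of $U$ and $\A^n_k$ has trivial cotangent bundle, so 1 implies 2. Under condition~2, the projection formula gives
$$\deg(f)\,c_i(\Omega^1_U)=f_*\big(c_i(f^*\Omega^1_U)\cap[V]\big)=0$$
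for $i\geq1$, which proves 3.

Assume condition~3. The Chern character is an isomorphism from $K_0(U)\otimes\QQ$ to $\CH^*(U)\otimes\QQ$ (cf.~\cite[Example~15.2.16]{Fulton}), so $[\Omega^1_U]-n$ is torsion. By Theorem~\ref{bundles} there is a connected \'etale cover $U_1\to U$ on which $\Omega^1_U$ becomes trivial. This means that $\Omega^1_{U_1}$ is trivial. By Theorem~\ref{parallel}, some connected \'etale cover of $U_1$ is an \'etale cover of $\A^n_k$.
\end{proof}

By the \emph{universal cover} of a smooth variety we mean the inverse limit of its pointed connected \'etale covers.

\begin{coro}\label{universal}
The universal covers of $U$ and $\A^n_k$ are isomorphic as $k$-schemes if and only if the Chern classes of $U$ are torsion. In that case $\pi_1(U)$ and $\pi_1(\A^n_k)$ have isomorphic open subgroups.
\end{coro}

\begin{proof}
Commensurable varieties have isomorphic universal covers, and the fundamental group of a common cover is open in both fundamental groups. Conversely, if the universal covers are isomorphic, then $\Omega^1_U$ becomes trivial on the universal cover of $U$. It is then trivial on a finite cover, and Theorem~\ref{main} applies.
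\end{proof}

\begin{rema}
Theorem~\ref{main} holds over any field of characteristic $p$, with the same proof. Over a finite field, one takes for the $u_i$ in Theorem~\ref{parallel} a full set of generators of $A$, which only affects the bound on the degree.
\end{rema}

\section{Differential relations. Formal and true solutions}

Theorem~\ref{parallel} passes from an arbitrary basis of $1$-forms to a basis of exact forms. We now show that this is an instance of a general principle. The first step is to remove the condition $\lambda=0$ from Proposition~\ref{framed}, so that it applies to the Frobenius morphism of any smooth affine variety.

\begin{theo}\label{skolem}
For a smooth quasi-projective scheme $X$ over an affine $\FF_p$-scheme $S$, the following conditions are equivalent:
\begin{enumerate}
\item $X$ has an \'etale quasi-section.
\item $X$ has a syntomic quasi-section.
\end{enumerate}
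\end{theo}

\begin{proof}
\'Etale morphisms are syntomic, so we assume condition~2. All the data are finitely presented, so we may suppose that $S=\Spec A$ with $A\neq0$ finitely generated over $\FF_p$. Let $\Spec B\to X$ be a syntomic quasi-section. Apply property~3 of Proposition~\ref{ktheory} to the ring $B$. It gives a framed $B$-algebra $B_1$ and a projective $B_1$-module $V$ of constant rank $r$ such that
$$\lambda(B_1/A)=\lambda(B/A)\otimes_BB_1=[F^*V]-[V].$$
Let $J\subset\Sym_{B_1}V$ be the ideal generated by the $p$-th powers of the elements of $V$, and put $B_2=(\Sym_{B_1}V)/J$. Locally on $\Spec B_1$ this algebra is $B_1[y_1,\dots,y_r]/(y_1^p,\dots,y_r^p)$. So it is finite, syntomic and faithfully flat over $B_1$, and $J/J^2\cong F^*V\otimes B_2$. Hence
$$\lambda(B_2/B_1)=\big([V]-[F^*V]\big)\otimes_{B_1}B_2 .$$
By \eqref{additive}, $\lambda(B_2/A)=0$. Thus $\Spec B_2\to\Spec B\to X$ is a framed quasi-section, and Proposition~\ref{framed} applies.
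\end{proof}

We use the language of Gromov~\cite{Gromov}. Let $U$ be a smooth affine variety and let $X\to U$ be smooth and quasi-projective. Write $\Delta^r\subset U\times U$ for the $r$-th infinitesimal neighbourhood of the diagonal. For a $U$-scheme $T$, let $\Delta^r_T$ be the fibre product of $T$ and $\Delta^r$ along the first projection, regarded as a $U$-scheme through the second. The scheme $J^r$ of $r$-jets of sections of $X$ is defined by
$$J^r(T)=\Hom_U(\Delta^r_T,X).$$
If $W$ is \'etale over $U$, then $\Delta^r_W$ is the $r$-th neighbourhood of the diagonal of $W$, and a $U$-morphism $s:W\to X$ has a jet $j^rs=s\circ{\rm pr}_2\in J^r(W)$.

An \emph{open differential relation} is an open subscheme $\RR\subset J^r$. A \emph{formal solution} over $W$ is an element of $\RR(W)$. A \emph{solution} over $W$ is a $U$-morphism $s:W\to X$ with $j^rs\in\RR(W)$.

\begin{theo}\label{hprinciple}
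For an open differential relation $\RR$ over a smooth affine variety $U$, the following conditions are equivalent:
\begin{enumerate}
\item $\RR$ has a formal solution over some \'etale cover of $U$.
\item $\RR$ has a solution over some \'etale cover of $U$.
\end{enumerate}
\end{theo}

\begin{proof}
The jet of a solution is a formal solution. For the converse, we may replace $U$ by a connected \'etale cover and start from a formal solution $\sigma:\Delta^r\to X$ over $U$ itself. Since $\Delta^r$ is affine, $\sigma$ lifts to the affine scheme $X'$ of (c). Replacing $X$ by $X'$ and $\RR$ by its inverse image, we may assume that $X$ is affine.

Let $q>r$ be a power of $p$ and let $U\to U'$ be the relative $q$-th power Frobenius over $k$. It is a finite syntomic universal homeomorphism. Let $Y$ be the Weil restriction of $X$ along it, so that
$$Y(T)=\Hom_U(T\times_{U'}U,X)$$
for every $U'$-scheme $T$. It is smooth and affine over $U'$ (cf.~\cite[\S7.6]{BLR}). The subscheme $U\times_{U'}U$ of $U\times U$ is defined by the elements $(a\otimes1-1\otimes a)^q$, so it is a nilpotent thickening of $\Delta^r$. Restriction to $\Delta^r$ defines a $U$-morphism
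$$\rho:Y\times_{U'}U\longrightarrow J^r .$$
The projection $Y\times_{U'}U\to Y$ is a homeomorphism. Hence $\rho^{-1}(\RR)=Y^\circ\times_{U'}U$ for an open subscheme $Y^\circ\subset Y$.

Since $X$ is smooth over $U$, the morphism $\sigma$ extends to the affine scheme $U\times_{U'}U$. This extension is a point of $Y(U)$ whose image under $\rho$ is $\sigma$, so it belongs to $Y^\circ(U)$. Thus $Y^\circ\to U'$ has a syntomic quasi-section. By Theorem~\ref{skolem}, there are an \'etale cover $W'\to U'$ and a point $y\in Y^\circ(W')$.

Put $W=W'\times_{U'}U$, which is an \'etale cover of $U$. By the definition of $Y$, the point $y$ is a $U$-morphism $s:W\to X$. The pull-back of $y$ to $W$ is the morphism $s\circ{\rm pr}_2$ on $W\times_{U'}U=W\times_{W'}W$, and its image under $\rho$ is $j^rs$. Since $y$ factors through $Y^\circ$, we get $j^rs\in\RR(W)$.
\end{proof}

This is an algebraic form of the existence part of the $h$-principle. No ampleness or invariance condition is imposed on $\RR$, and no homotopy between $\sigma$ and $j^rs$ is asserted. Here are the counterparts of the classical existence theorems for immersions, submersions and symplectic forms on open manifolds (cf.~\cite{Gromov}).

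\begin{coro}
For a smooth affine variety $U$, the following properties hold:
\begin{enumerate}
\item Let $f:U\to V$ be a morphism to a smooth quasi-projective variety. If some bundle map $T_U\to f^*T_V$ has rank at least $e$ at every point, then some \'etale cover of $U$ has a morphism to $V$ whose differential has rank at least $e$ at every point.
\item If $U$ carries a non-degenerate $2$-form, then some \'etale cover of $U$ carries an exact symplectic form.
\end{enumerate}
\end{coro}

\begin{proof}
For the first assertion take $X=U\times V$ and $r=1$. A section of $J^1$ consists of a morphism $f$ and a bundle map $T_U\to f^*T_V$, and the condition on the rank is open. For the second, let $X$ be the cotangent bundle. Exterior differentiation is a surjection of vector bundles $J^1\to\Omega^2_U$. As $U$ is affine, the given $2$-form lifts to a formal solution of the open relation ``$d\alpha$ is non-degenerate''.
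\end{proof}

\section{Examples and complements}

\subsection{One-pointed curves}

Let $X$ be a smooth proper curve of genus $g\geq1$, with canonical divisor $K_X$ and Jacobian $J$, and let $P\in X(k)$. Put $\kappa=[(2g-2)P-K_X]\in J(k)$. By~\cite{Zapponi}, the curve $X\setminus P$ is an \'etale cover of the line exactly when $\kappa=0$ and the Cartier operator kills the form with divisor $(2g-2)P$.

Since $\Pic(X\setminus P)\cong J(k)$, Theorem~\ref{main} says that $X\setminus P$ is commensurable with the line exactly when $\kappa$ is torsion. When $\kappa=0$, Theorem~\ref{parallel} shows that a cover of degree at most $4p^2$ suffices, whatever the genus.

\begin{exem}
Let $p>2$ and let $E\setminus0_E$ be given by $y^2=f(x)$, with $f$ a separable cubic. Choose polynomials $a,b$ with $af+bf'=1$. Then $dx/y=ay\,dx+2b\,dy$, and the polynomial $D$ of Section~2 is
$$D=1+\big(a'f+\tfrac12af'\big)c_1+2b'y\,c_2 .$$
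The equations
$$c_1^{2p}=(c_1-x)D^p,\qquad c_2^{2p}=(c_2-y)D^p$$
define an \'etale cover of $E\setminus0_E$, on which the exact form $d(ayc_1+2bc_2)=D\,dx/y$ has no zero.
\end{exem}

The passage to a cover is needed in every dimension. Let $E$ be ordinary and put $U=(E\setminus0_E)^n$. The cotangent bundle of $U$ is trivial and its units are constant, so every nowhere vanishing $n$-form is a constant multiple of the invariant one. The Cartier operator does not kill this form, so it is not exact. Hence $U$ has no \'etale morphism to $\A^n_k$.

\subsection{Varieties of arbitrary dimension}

\begin{prop}
Any two varieties of the same dimension in the following list are commensurable:
\begin{enumerate}
\item smooth complete intersections in an affine space;
\item connected linear algebraic groups, and affine open subsets of abelian varieties;
\item complements of hypersurface sections in smooth projective complete intersections, in particular complements of hypersurfaces in $\PP^n_k$.
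\end{enumerate}
\end{prop}

\begin{proof}
The cotangent bundle is stably trivial in the first case and trivial in the second. In the third case the Chern classes are multiples of powers of the hyperplane class, which becomes torsion once a hypersurface section is removed. By Theorem~\ref{main}, each variety is commensurable with affine space.
\end{proof}

\subsection{Surfaces}

\begin{prop}
A smooth affine surface over $\overline\FF_p$ is commensurable with the plane if and only if its canonical bundle has finite order.
\end{prop}

\begin{proof}
Every closed point lies on an affine curve, and the normalization of this curve has torsion Picard group. So $\CH^2$ is a torsion group, and only $c_1$ matters in Theorem~\ref{main}.
\end{proof}

\begin{exem}
Over any $k$, let $U$ be the complement in $\PP^1_k\times\PP^1_k$ of an irreducible curve of bidegree $(a,b)$, with $a,b>0$. Then $\CH^2(U)=0$ and $\Pic(U)=\ZZ^2/\ZZ(a,b)$, and the canonical class is $(-2,-2)$. So $U$ is commensurable with $\A^2_k$ if and only if $a=b$. In particular, the smooth affine surfaces over $\overline\FF_p$, unlike the curves, do not form a single commensurability class.
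\end{exem}

\begin{thebibliography}{99}

\bibitem{Achinger} P. Achinger, \emph{Wild ramification and $K(\pi,1)$ spaces}, Invent. Math. 210 (2017), 453--499.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Elkik} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.

\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, \emph{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021), 431--549.

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{FL} W. Fulton, S. Lang, \emph{Riemann--Roch algebra}, Springer, 1985.

\bibitem{Gabber_1} O. Gabber, \emph{$K$-theory of Henselian local rings and Henselian pairs}, Contemp. Math. 126 (1992), 59--70.

\bibitem{Gabber_2} O. Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. 87 (1994), 325--335.

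\bibitem{Gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Jouanolou} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341 (1973), 293--316.

\bibitem{Kedlaya} K. S. Kedlaya, \emph{More \'etale covers of affine spaces in positive characteristic}, J. Algebraic Geom. 14 (2005), 187--192.

\bibitem{LS} H. Lange, U. Stuhler, \emph{Vektorb\"undel auf Kurven und Darstellungen der algebraischen Fundamentalgruppe}, Math. Z. 156 (1977), 73--83.

\bibitem{Quillen} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. 96 (1972), 552--586.

\bibitem{Raynaud} M. Raynaud, \emph{Anneaux locaux hens\'eliens}, Lecture Notes in Math. 169, Springer, 1970.

\bibitem{Suslin_1} A. A. Suslin, \emph{On stably free modules}, Mat. Sb. 102 (1977), 537--550.

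\bibitem{Suslin_2} A. A. Suslin, \emph{On the $K$-theory of algebraically closed fields}, Invent. Math. 73 (1983), 241--245.

\bibitem{Tamagawa_1} A. Tamagawa, \emph{Unramified Skolem problems and unramified arithmetic Bertini theorems in positive characteristic}, Doc. Math., Extra Vol. Kato (2003), 789--831.

\bibitem{Tamagawa_2} A. Tamagawa, \emph{Correspondences on curves in positive characteristic}, in \emph{Abelian varieties and number theory}, Contemp. Math. 767, 2021.

\bibitem{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\bibitem{Zapponi} L. Zapponi, \emph{On the $1$-pointed curves arising as \'etale covers of the affine line in positive characteristic}, arXiv:math/0309386.

\bibitem{Zariski} O. Zariski, \emph{The theorem of Riemann--Roch for high multiples of an effective divisor on an algebraic surface}, Ann. of Math. 76 (1962), 560--615.

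\end{thebibliography}

\end{document}
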